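# Sharp Bounds in the Degree for the Number of Solutions to Decomposable Form Equations and Inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a decomposable form of degree $d$ in $n$ variables with integer coefficients. We show that if $|F(\mathbf x)|=1$ has finitely many integer solutions, then it has $O_n(d^{n-1})$. This extends the Bombieri–Schmidt theorem on Thue equations to any number of variables. For $F$ of finite type we show that $|F(\mathbf x)|\le m$ has $O_n(d^{n-1}m^{n/d})$ solutions, and $O_n(m^{n/d}+d^{n-1}m^{1/d})$ if $F$ is a norm form. All three bounds are best possible. We also bound the number of families of $S$-integral solutions over a number field, again with the exponent $n-1$ on the degree.

## Introduction

Let $F(\mathbf X)\in\mathbb Z[\mathbf X]$ be a form of degree $d$ in $n\ge2$ variables which is *decomposable*, that is, a product of linear forms over $\mathbb C$. For $m\ge1$ let $N_F(m)$ be the number of $\mathbf x\in\mathbb Z^n$ with
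$$|F(\mathbf x)|\le m,\tag{1}$$
and let $V(F)$ be the volume of $\{\mathbf x\in\mathbb R^n:|F(\mathbf x)|\le1\}$. Following Thunder, we say that $F$ is of *finite type* if its restriction to every non-zero rational subspace has finite volume. He proved the following theorem, which settled a conjecture of Schmidt.

**[T1, Theorem 2].** *$N_F(m)$ is finite for every $m$ exactly when $F$ is of finite type, and then $N_F(m)\le c(n,d)\,m^{n/d}$.*

In [T2] Thunder studied how $N_F(m)$, and its difference from $m^{n/d}V(F)$, depend on the height of $F$. Stewart [St] later admitted forms with rational zeros. These papers leave open the dependence on the degree, and Thunder remarks in [T2] that his constants would be poor, since they come from the quantitative subspace theorem.

For irreducible binary forms this dependence is classical. Bombieri and Schmidt [BS] showed that the Thue equation $|F(x,y)|=1$ has $O(d)$ solutions, which is best possible. Schmidt [S3, Chap. III] obtained $N_F(m)\ll dm^{2/d}(1+\log m^{1/d})$. In more variables, Schmidt [S2] gave the first bound independent of the coefficients, for norm forms. The best general bound known to us is Evertse's.

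**[E1].** *If $|F(\mathbf x)|=1$ has finitely many integer solutions, then up to sign it has at most $(2^{33}d^2)^{n^3}$.*

For the inequality (1) with $F$ a non-degenerate norm form, Evertse's bound [E2] contains the factor $(16d)^{(n+7)^3/3}$, and for $n\ge3$ a power of $m$ larger than $m^{n/d}$.

Our purpose is to find the true dependence on the degree, for every $n$. Throughout, $c$ denotes a positive absolute constant which may change from line to line, and **constants implied by $\ll$ depend only on $n$.**

**Theorem 1.** *Let $F\in\mathbb Z[\mathbf X]$ be a decomposable form of degree $d$ in $n$ variables. If $|F(\mathbf x)|=1$ has finitely many integer solutions, then it has at most $n^{cn^2}d^{n-1}$.*

This follows from a result with no finiteness hypothesis. Let $K$ be a number field, $S$ a set of $s$ places containing the archimedean ones, and $\mathcal O_S$ the ring of $S$-integers. For a decomposable form $F\in\mathcal O_S[\mathbf X]$ consider
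$$F(\mathbf x)\in\mathcal O_S^*,\qquad \mathbf x\in\mathcal O_S^n.\tag{2}$$
Call a subspace $W\subseteq K^n$ *toric* if $F|_W$ is non-zero and has exactly $\dim W$ pairwise non-proportional linear factors. The solutions in a toric subspace form a *family*. Every line through a solution is toric. In general a family consists of the $S$-units of an étale $K$-algebra which lie in a given lattice (see section 3).

**Theorem 2.** *Suppose the linear factors of $F$ have rank $n$, and no irreducible factor of $F$ over $K$ has degree greater than $d$. Then the solutions to (2) are the union of at most*
$$(c^nsd)^{n-1}+n^{cn^2s}$$
*families.*

The corresponding bounds of Evertse [E1] and of Evertse and Győry [EG] have the shape $(2^{33}(\deg F)^2)^{O(n^3s)}$. In Theorem 2 the exponent of the degree does not depend on $S$ or $K$ at all.

For the inequality we prove the following.

**Theorem 3.** *If $F\in\mathbb Z[\mathbf X]$ is a decomposable form of finite type, of degree $d$ in $n$ variables, then*
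$$N_F(m)\ll d^{n-1}m^{n/d}.$$

By a *norm form* we mean a constant multiple of a power of an irreducible decomposable form. By [S1] and [T1], a norm form is of finite type exactly when it is non-degenerate.

**Theorem 4.** *If in addition $F$ is a norm form, then*
$$N_F(m)\ll m^{n/d}+d^{n-1}m^{1/d}.$$

So for norm forms and $m\ge d^d$, the constant in Schmidt's conjecture can be taken independent of the degree. The dependence on $d$ and $m$ in these results cannot be improved.

**Theorem 5.** *Let $d\ge3n$ and $m\ge1$. For each of Theorems 1, 3 and 4 there is a form of degree $d$ in $n$ variables which satisfies the hypotheses and attains the bound, up to a factor depending only on $n$.*

We make no claim that the dependence on $n$ or $s$ is optimal.

Here is the idea of the proofs. The subspace theorem detects a solution through a choice of $n$ linear factors at each place of $S$. Running through all choices costs $d^{ns}$, and this cost recurs in each dimension. We give the exceptional subspaces fractional weights instead, and show that a total weight linear in $d$ is enough.

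This rests on a dichotomy. Either a *random* choice of factors detects the solution with probability independent of $d$, or some factors are exceptionally small at the solution. A factor which is small with exponent $k$ confines the solution to $\ll\log^2(2+d/k)$ subspaces. When $k$ is much smaller than $d$, many factors are small at once, and this multiplicity pays for the logarithm.

The only deep input is the theorem of Evertse and Ferretti [EF]. We also use several familiar devices:

- descent through subspaces and normalization at a smallest solution, as in [BS], [S2] and [E1];
- Mahler's discretization of exponents;
- the ratios $\prod|L_i(\mathbf x)|/|\det(L_i)|$ and the decomposition into boxes from [S3] and [T1].

## 1. Preparatory Lemmas

We write $A\preceq B$ for $A\le n^cB$, and $z^+=\max\{z,0\}$.

A *cover* of $\mathcal X\subseteq K^n$ assigns non-negative weights to finitely many proper subspaces, so that the subspaces through any point of $\mathcal X$ have total weight at least 1. We write $\operatorname{cov}(\mathcal X)\le A$ if there is a cover of total weight at most $A$. Let $\pi(\mathcal X)$ be the supremum of $|\mathcal X\cap W|$ over proper subspaces $W$. For finitely many $p_i\ge0$ we clearly have
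$$|\mathcal X|\le\operatorname{cov}(\mathcal X)\,\pi(\mathcal X),\qquad \operatorname{cov}(\mathcal X)\le\sum_ip_i\operatorname{cov}(\mathcal X_i)\ \text{ if }\ \sum_ip_i1_{\mathcal X_i}\ge1\text{ on }\mathcal X.\tag{3}$$

Let $G=\operatorname{Gal}(\overline{\mathbb Q}/K)$, and let $\mathbb E_\sigma$ be the average over $G$. For a place $v$ of $K$ above $p\le\infty$, normalize $|\cdot|_v$ to equal $|\cdot|_p^{[K_v:\mathbb Q_p]/[K:\mathbb Q]}$ on $\mathbb Q$, and fix an extension to $\overline{\mathbb Q}$. Let $\varepsilon_v$ be this exponent if $v$ is archimedean, and 0 otherwise. Then $\sum_v\varepsilon_v=1$, and the product formula reads $\sum_v\mathbb E_\sigma\log|\sigma a|_v=0$.

If $E/K$ is finite and Galois, a pair $(v,\sigma)$ determines a place $w\mid v$ of $E$ by
$$|\sigma a|_w=|a|_v^{n_w}\quad(a\in E),\qquad n_w=[E_w:K_v]/[E:K].\tag{4}$$
Each $w\mid v$ arises from a proportion $n_w$ of the $\sigma$.

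Coordinates $X_1,\dots,X_n$ are *admissible* if each $X_k$ is a $K$-rational linear form multiplied by a number having a power in $K^*$. Then $G$ multiplies each $X_k$ by roots of unity. In particular $\sum_v\log|\det(\mathbf y_1,\dots,\mathbf y_n)|_v=0$ for independent $\mathbf y_j\in K^n$.

In such coordinates let $\|\mathbf x\|_v$ and $\|L\|_v$ be the maximum norms of a point $\mathbf x\in K^n$ and of the coefficients of a linear form $L$. The absolute logarithmic heights are $h(\mathbf x)=\sum_v\log\|\mathbf x\|_v$ and $h(L)=\sum_v\mathbb E_\sigma\log\|\sigma L\|_v$. For $L(\mathbf x)\ne0$ put
$$\lambda_v(L,\mathbf x)=\log\frac{n^{\varepsilon_v}\|L\|_v\|\mathbf x\|_v}{|L(\mathbf x)|_v}\ge0 .$$
The product formula gives $\sum_v\mathbb E_\sigma\lambda_v(\sigma L,\mathbf x)=h(\mathbf x)+h(L)+\log n$. So if $L$ has at most $d$ conjugates, then
$$\lambda_v(L,\mathbf x)\le d\big(h(\mathbf x)+h(L)+\log n\big).\tag{5}$$

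A *basis* is a set $I$ of $n$ linearly independent linear forms.

**Lemma 1 [EF, Theorem 2.1].** *Let $0<\delta\le1$. Let $\mathcal M$ be a set of at most $R$ linear forms over a number field $E$, each with a coefficient equal to 1. For each place $w$ of $E$ take a basis $I_w\subseteq\mathcal M$ and reals $c_w(L)$, $L\in I_w$. Suppose that almost all of these reals are zero, and that*
$$\sum_{L\in I_w}c_w(L)=0,\qquad\sum_w\max_{L\in I_w}c_w(L)\le1.$$
*Consider the $\mathbf x\in E^n$ which satisfy*
$$\sum_w\max_{L\in I_w}\big(\log|L(\mathbf x)|_w-qc_w(L)\big)\le\frac1n\sum_w\log|\det I_w|_w-\delta q\tag{6}$$
*for some $q\ge\max\{\log n+\max_{\mathcal M}h(L),\ \delta^{-1}\log n\}$. They lie in at most*
$$10^64^nn^{10}\delta^{-3}\log(3R/\delta)\log(\delta^{-1}\log3R)$$
*proper subspaces.*

In [EF] the condition is $e^q\ge\max\{H^{1/R},n^{1/\delta}\}$, where $H$ is the height of the vector of all $n\times n$ determinants of the forms used. Ours implies it, since Hadamard's inequality gives $\log H\le\frac n2\log n+R\max h(L)$.

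The next lemma concerns a single form. The point of (a) is that for a large exponent only a few of its conjugates need be used.

**Lemma 2.** *Let $L$ have at most $d$ conjugates over $K$, and let $v$ be a place of $K$.*

*(a) For $k\ge4n$, the $\mathbf x\in K^n$ with $\lambda_v(L,\mathbf x)\ge k(h(\mathbf x)+h(L)+\log n)$ lie in $\preceq4^n\log^2(2+d/k)$ proper subspaces.*

*(b) For any $T_0$, the $\mathbf x\in K^n$ with $h(\mathbf x)+\log n\le T_0$ and $\lambda_v(L,\mathbf x)>nT_0$ lie in one proper subspace.*

*Proof.* We may suppose that the coefficient of $X_1$ in $L$ is a largest one at $v$. Write $(\sigma L)^*$ for $\sigma L$ divided by its coefficient of $X_1$.

(a) Let $L$ have $d'$ conjugates, and select $\lceil4nd'/k\rceil$ of them. Take a large Galois extension $E$. Let $\Omega$ be the set of places $w\mid v$ arising in (4) from some $\sigma$ with $\sigma L$ selected. Then $\theta=\sum_{w\in\Omega}n_w\ge4n/k$.

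For $w\in\Omega$ choose such a $\sigma$ and put $I_w=\{(\sigma L)^*,X_2,\dots,X_n\}$. Let $c_w$ be $-(n-1)n_w/\theta$ on the first form and $n_w/\theta$ on the others. At all other places use the coordinates, with $c_w=0$. Every $I_w$ has determinant 1.

Given $\mathbf x$, put $T=h(\mathbf x)+h(L)+\log n$ and $q=2T$. Since $nq/\theta\le kT/2$, for $w\in\Omega$ we have
$$\log|(\sigma L)^*(\mathbf x)|_w\le\log\|\mathbf x\|_w+n_w(\log n-kT)\le\log\|\mathbf x\|_w-nqn_w/\theta.$$
So the left side of (6) is at most $h(\mathbf x)-q\le-q/2$. Apply Lemma 1 with $\delta=1/2$ and $R=n+\lceil4nd/k\rceil$.

(b) Suppose $\mathbf y_1,\dots,\mathbf y_n$ are independent points of this kind. Their determinant is unchanged if $X_1$ is replaced by $L^*$. Use this at $v$ and the trivial bound elsewhere. The product formula gives $0<\log(n\cdot n!)+\sum_jh(\mathbf y_j)-nT_0\le0$, which is absurd. ∎

A *system* is a finite, $G$-stable set $\mathcal L$ of pairwise non-proportional linear forms of rank $n$. A *circuit* is a minimal linearly dependent subset. Being equal or lying in a common circuit is an equivalence relation, and the spans of its classes, the *components*, form a direct sum [O, Chap. 4]. A set of forms with only one component is *connected*.

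A connected set of rank $n$ has a connected subset of rank $n$ with fewer than $2n$ elements. Indeed, fix a basis in it. The supports of the remaining forms must link all members of this basis together, and $n-1$ supports suffice for that. Any set of forms containing such a subset is again connected.

Let $\mu$ be the $G$-invariant probability measure on $\mathcal L$ which gives all orbits the same mass. Suppose there are at most $2n$ orbits. Then for $f\ge0$ and any $G$-invariant probability measure $\nu$ on the bases in $\mathcal L$,
$$\mathbb E_\sigma f(\sigma L)\le2n\,\mathbb E_\mu f,\qquad\mathbb E_\nu\sum_{L\in I}f(L)\le2n^2\,\mathbb E_\mu f.\tag{7}$$

Given such a $\nu$ and a point $\mathbf x\in K^n$ at which no form of $\mathcal L$ vanishes, put
$$\phi_v(I,\mathbf x)=\log\frac{\prod_{L\in I}|L(\mathbf x)|_v}{|\det I|_v},\qquad\bar\phi_v(\mathbf x)=\mathbb E_\nu\phi_v(I,\mathbf x),$$
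$$Y_v(I,\mathbf x)=\bar\phi_v(\mathbf x)-\phi_v(I,\mathbf x),\qquad\tau_v(\mathbf x)=\mathbb E_\nu|Y_v(I,\mathbf x)|,\qquad\tau(\mathbf x)=\sum_v\tau_v(\mathbf x).$$
Neither a rescaling of the forms nor a change of coordinates affects $Y_v$. By the product formula,
$$\sum_v\bar\phi_v(\mathbf x)=0.\tag{8}$$

**Lemma 3.** *The measure $\nu$ can be chosen so that the following holds for all $v,\mathbf x,\mathbf y$. If $f(L)=\log|L(\mathbf x)/L(\mathbf y)|_v$, and $\bar f(L)$ is the $\mu$-mean of $f$ on the component of $L$, then*
$$\mathbb E_\mu|f-\bar f|\le2\tau_v(\mathbf x)+2\tau_v(\mathbf y).$$

*Proof.* Draw $L$ from $\mu$, and then $L'$ from $\mu$ conditioned on the component of $L$. Next draw $A$ uniformly from the $(n-1)$-element subsets of $\mathcal L$ for which $I=A\cup\{L\}$ and $I'=A\cup\{L'\}$ are both bases. Such subsets exist: if $L\ne L'$, remove $L'$ from a circuit through both forms and extend what remains to a basis $I$.

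The construction is symmetric and $G$-invariant, so $I$ and $I'$ have the same $G$-invariant law $\nu$. We have
$$f(L)-f(L')=Y_v(I',\mathbf x)-Y_v(I,\mathbf x)-Y_v(I',\mathbf y)+Y_v(I,\mathbf y),$$
and $\mathbb E_\mu|f-\bar f|\le\mathbb E|f(L)-f(L')|$. ∎

The last lemma concerns $K=\mathbb Q$, the standard coordinates and $\phi=\phi_\infty$. Say that $\mathcal X\subset\mathbb Z^n$ has *diameter* at most $R$ for $\mathcal L$ if $\big|\log|L(\mathbf x)/L(\mathbf y)|\big|\le R$ for all $\mathbf x,\mathbf y\in\mathcal X$ and $L\in\mathcal L$. Such a set is finite. Given $\mathbf x_0\in\mathcal X$, let $\operatorname{osc}(I,\mathbf x)$ be the maximum minus the minimum of $\log|L(\mathbf x)/L(\mathbf x_0)|$ over $L\in I$.

**Lemma 4.** *Let $\mathcal X$ have diameter at most $R\ge1$ for $\mathcal L$. Let $\nu$ be any probability measure on the bases in $\mathcal L$, let $A\ge0$ and let $0<\epsilon\le1$. The number of $\mathbf x\in\mathcal X$ with*
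$$\mathbb E_\nu\big(A-\phi(I,\mathbf x)-\epsilon\operatorname{osc}(I,\mathbf x)\big)^+\ge1\tag{9}$$
*is $\ll e^A\epsilon^{1-n}+(A+R)R^{n-1}\pi(\mathcal X)$.*

*Proof.* We may assume that $\mathcal X$ contains $n$ independent points. Their determinant is a non-zero integer, so $|\det I|\le n!e^{nR}\prod_{L\in I}|L(\mathbf x)|$ for all $\mathbf x\in\mathcal X$. Hence the bracket $Z(I,\mathbf x)$ in (9) satisfies $Z^+\ll A+R$. The number to be estimated is therefore at most
$$\mathbb E_\nu\sum_{0\le l\ll A+R}\#\{\mathbf x\in\mathcal X:Z(I,\mathbf x)\ge l\}.$$

Fix an integer $l$ and a basis $I=\{L_1,\dots,L_n\}$. Put $u_i=\log|L_i(\mathbf x)/L_i(\mathbf x_0)|$, and classify the points with $Z\ge l$ by the vector $\mathbf k=(\lfloor u_i-u_n\rfloor)_{i<n}$. There are $\ll R^{n-1}$ classes, and $\operatorname{osc}\ge\|\mathbf k\|_\infty-1$. Within a class the vectors $(|L_i(\mathbf y)|)_i$ are proportional up to bounded factors. So any $n$ points of a class satisfy
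$$|\det(\mathbf y_1,\dots,\mathbf y_n)|\ll\exp\Big(\frac1n\sum_j\phi(I,\mathbf y_j)\Big)\ll e^{A-l-\epsilon\|\mathbf k\|_\infty}.$$

A class which does not span has at most $\pi(\mathcal X)$ points. In a class which spans, choose $\mathbf y_1,\dots,\mathbf y_n$ with the largest absolute determinant $\Delta$. By Cramer's rule the class lies in $\{\sum t_j\mathbf y_j:|t_j|\le1\}$, which contains at most $3^n\Delta$ integer points. Summing over $\mathbf k$ and $l$ proves the lemma. ∎

## 2. Intermediate Results

All the upper bounds rest on the following proposition.

**Proposition 1.** *Let $\mathcal L$ be a connected system over $K$ in $n\ge2$ variables with at most $2n$ orbits, each of size at most $d$. Let $S$ be a set of $s$ places containing the archimedean ones, and let $D\ge0$. Let $\mathcal X\subseteq K^n$ be a set on which no form of $\mathcal L$ vanishes. Suppose there are reals $b_v(L)$ for $v\notin S$, almost all zero, such that every $\mathbf x\in\mathcal X$ satisfies*
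$$\log|L(\mathbf x)|_v\le b_v(L),\qquad\sum_{v\notin S}\mathbb E_\mu\big(b_v(L)-\log|L(\mathbf x)|_v\big)\le D.\tag{10}$$
*Then $\mathcal X=\mathcal X'\cup\mathcal X''$, where*
$$\operatorname{cov}(\mathcal X')\le4^nn^csd+n^{cns}$$
*and*
$$\left|\log\left|\frac{L(\mathbf x)L'(\mathbf y)}{L'(\mathbf x)L(\mathbf y)}\right|_v\right|\le n^cD\qquad(\mathbf x,\mathbf y\in\mathcal X'',\ L,L'\in\mathcal L,\ v\in S).\tag{11}$$
*If $D=0$, we may take $\mathcal X''$ to be empty.*

*Proof.* Take $\nu$ from Lemma 3. We may assume that $\mathcal X$ spans $K^n$.

**Step 1: coordinates.** Choose $\mathbf x_1,\dots,\mathbf x_n\in\mathcal X$ in turn, with $\mathbf x_k$ outside the span of its predecessors and $\tau(\mathbf x_k)$ within 1 of the infimum over such points. Place the points of $\mathcal X$ in the span of $\mathbf x_1,\dots,\mathbf x_{n-1}$ in $\mathcal X'$. For any other $\mathbf x\in\mathcal X$ put $t=t(\mathbf x)=1+\tau(\mathbf x)$. Then $\tau(\mathbf x_k)\le t$ for all $k$.

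Rescale the forms so that $L(\mathbf x_1)=1$, and shift the $b_v(L)$ accordingly. Put
$$\rho_v(\mathbf y)=\mathbb E_\mu\log|L(\mathbf y)|_v,\qquad\ell_v(L,\mathbf y)=\log|L(\mathbf y)|_v-\rho_v(\mathbf y).$$
By Lemma 3,
$$\sum_v\mathbb E_\mu|\ell_v(L,\mathbf y)|\le4t\qquad\text{for }\mathbf y\in\{\mathbf x,\mathbf x_1,\dots,\mathbf x_n\}.\tag{12}$$

For a suitable positive integer $N$, the polynomial $P=\prod L^{N\mu(L)}$ lies in $K[\mathbf X]$, and $N\rho_v(\mathbf y)=\log|P(\mathbf y)|_v$. In particular $\sum_v\rho_v(\mathbf y)=0$. Take $\beta_k$ with $\beta_k^N=P(\mathbf x_k)$ and $\beta_1=1$. From now on we use the admissible coordinates $X_k(\sum_jy_j\mathbf x_j)=\beta_ky_k$.

Each $L$ now has first coefficient 1, and $\log\|L\|_v=\max_k\ell_v(L,\mathbf x_k)\ge0$. So $h(L)\preceq t$ by (7) and (12). For any basis $I$, Cramer's rule gives
$$\|\mathbf x\|_v|\det I|_v\le(n!)^{\varepsilon_v}\max_{L\in I}|L(\mathbf x)|_v\prod_{L\in I}\|L\|_v.$$
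Take logarithms, average over $\nu$ and sum over $v$. By (7) and (12) again, $h(\mathbf x)\preceq t$. Thus, for an absolute constant $c_1>0$,
$$h(\mathbf x)+h(L)+\log n\le T:=n^{c_1}t\qquad(L\in\mathcal L).\tag{13}$$

Applying (10) to $\mathbf x_1$ shows that $b_v(L)\ge0$ and $\sum_{v\notin S}\mathbb E_\mu b_v\le D$. Applying it to $\mathbf x$ then gives $\sum_{v\notin S}\mathbb E_\mu\big|\log|L(\mathbf x)|_v\big|\le2D$. Hence
$$\sum_{v\notin S}\mathbb E_\nu|\phi_v(I,\mathbf x)-\phi_v(I,\mathbf x_1)|\preceq D.\tag{14}$$

Put $\eta=n^{-c_2}$, where $c_2$ is a sufficiently large absolute constant. The exponents implied by $\preceq$ will not depend on $c_2$.

**Step 2: points with $\eta t<D$.** There are none if $D=0$. For such points $T\le T_0=n^{c_1}D/\eta$. By Lemma 2(b), outside at most $2nds$ proper subspaces they satisfy $0\le\lambda_v(L,\mathbf x)\le nT_0$ for all $v\in S$ and $L\in\mathcal L$. Let $\mathcal X''$ consist of those which do. The logarithm in (11) is a signed sum of four such $\lambda_v$, so (11) holds.

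It remains to cover the points with $D\le\eta t$.

**Step 3: heavy points.** Let $k$ run through the numbers $4n\cdot2^j\le d$ with $j\ge0$. Call $\mathbf x$ *heavy* if for some such $k$
$$\sum_{v\in S}\mu\{L:\lambda_v(L,\mathbf x)\ge kT\}\ge\frac{\eta}{\sqrt{kd}}.$$
By (3), (13) and Lemma 2(a), the heavy points have a cover of total weight
$$\preceq\eta^{-1}4^ns\sum_k\sqrt{kd}\,\log^2(2+d/k)\preceq\eta^{-1}4^nsd.$$

From now on $\mathbf x$ is not heavy. Let $\lambda_v^*$ equal $\lambda_v$ when $\lambda_v\ge4nT$, and 0 otherwise. Since $\lambda_v\le dT$ by (5),
$$\sum_{v\in S}\mathbb E_\mu\lambda_v^*(L,\mathbf x)\le\sum_k\frac{2kT\eta}{\sqrt{kd}}\le7\eta T.\tag{15}$$

**Step 4: random bases.** For a point $\mathbf y$, let $\nu_{v,\mathbf y}$ be the measure whose density with respect to $\nu$ is
$$1+\tfrac12\big(\operatorname{sgn}Y_v(I,\mathbf y)-\mathbb E_\nu\operatorname{sgn}Y_v(\cdot,\mathbf y)\big).$$
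This is a probability measure bounded by $2\nu$. Under it, $Y_v(\cdot,\mathbf y)$ has mean $\tau_v(\mathbf y)/2$.

For $v\notin S$ fix a basis $I_v$ minimizing $\phi_v(I,\mathbf x_1)+4\sum_{L\in I}b_v(L)$, and put $B=\sum_{v\notin S}\sum_{L\in I_v}b_v(L)$. These choices do not depend on $\mathbf x$. Note that $\phi_v(I,\mathbf x_1)=-\log|\det I|_v$.

Bound each minimum by the mean under $\nu_{v,\mathbf x_1}$, and use (14) to pass from $\mathbf x_1$ to $\mathbf x$. The means of the terms $b_v$ and the errors from (14) total $\preceq D\le\eta t$. So
$$4B-\sum_{v\notin S}\log|\det I_v|_v\le\sum_{v\notin S}\Big(\bar\phi_v(\mathbf x)-\frac{\tau_v(\mathbf x)}2\Big)+\frac t8.\tag{16}$$

For a choice of bases $\mathbf I=(I_v)_{v\in S}$ put
$$g(\mathbf x)=1+\sum_{v}\log|\det I_v|_v-\sum_{v\in S}\sum_{L\in I_v}\log|L(\mathbf x)|_v,\qquad\omega(\mathbf x)=\sum_{v\in S}\sum_{L\in I_v}|\ell_v(L,\mathbf x)|,$$
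where the first sum is over all places. Say that $\mathbf I$ *captures* $\mathbf x$ if
$$g(\mathbf x)\ge4B+8\eta\,\omega(\mathbf x)+t/8.\tag{17}$$
We claim that if the $I_v$, $v\in S$, are drawn independently from $\nu$, then
$$\Pr(\mathbf I\text{ captures }\mathbf x)\ge\frac{2^{-s}}{48n^{c_1+2}s}.\tag{18}$$

Consider
$$Z=1+\sum_{v\in S}Y_v(I_v,\mathbf x)+\frac12\sum_{v\notin S}\tau_v(\mathbf x)-8\eta\,\omega(\mathbf x)-\sum_{v\in S}\sum_{L\in I_v}\lambda_v^*(L,\mathbf x).$$
By (8) and (16), $Z\ge t/4$ implies (17). Under the product of the measures $\nu_{v,\mathbf x}$, the first three terms of $Z$ have total mean $1+\tau(\mathbf x)/2\ge t/2$. The two subtracted terms have mean $\preceq\eta t$, by (7), (12) and (15). So $Z$ has mean at least $3t/8$.

To bound $Z$ from above, put
$$\gamma_v(I)=\log\frac{n^{n\varepsilon_v}\prod_{L\in I}\|L\|_v}{|\det I|_v}\ge0.$$
Then $\phi_v(I,\mathbf x)=n\log\|\mathbf x\|_v+\gamma_v(I)-\sum_{L\in I}\lambda_v(L,\mathbf x)$, so
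$$Y_v(I,\mathbf x)\le\mathbb E_\nu\gamma_v+\sum_{L\in I}\lambda_v(L,\mathbf x).$$
Also $\sum_v\mathbb E_\nu\gamma_v\le nT$, by (13) and the product formula. Hence for every $\mathbf I$,
$$Z\le t+nT+4n^2sT\le6n^2sT.$$
It follows that $Z\ge t/4$ with probability at least $t/(48n^2sT)$ under the product measure. That measure is at most $2^s\nu^S$, and (18) follows.

**Step 5: the points captured by a fixed $\mathbf I$.** We show that they lie in at most $n^{cns}\log^2(2d)$ proper subspaces. We use twice that, for $A\ge1$, at most $(cA)^{ns}$ vectors of $\mathbb Z^{ns}$ have $\ell^1$-norm at most $Ans$.

*First suppose that $g=g(\mathbf x)\ge4n\log n$,* so that $g>4$. Put $q=g/(4\eta)$ and $\delta=\eta/n$. This and (17) give
$$\omega\le q/2,\qquad B\le\eta q,\qquad q\ge t/(32\eta)\ge T,\qquad q\ge\delta^{-1}\log n.$$
Define $r_v$, and $\xi_v(L)$ for $L\in I_v$, as follows.

- For $v\in S$, let $r_v=\rho_v(\mathbf x)$, and let $\xi_v(L)$ be $\ell_v(L,\mathbf x)/q$ rounded up to a multiple of $\eta/(ns)$.
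- For $v\notin S$, let $r_v=0$ and $\xi_v(L)=\eta b_v(L)/B$, or $\xi_v(L)=0$ if $B=0$.

Then $\log|L(\mathbf x)|_v\le r_v+q\xi_v(L)$ at every place, and $\sum_{v,L}|\xi_v(L)|\le\frac12+2\eta\le1$. As $\mathbf x$ varies, at most $n^{cns}$ tuples $\xi$ occur.

Let $c_v(L)$ be $\xi_v(L)$ minus its mean over $I_v$. Then $\sum_v\max_Lc_v(L)\le1$, and
$$\begin{aligned}\sum_v\max_{L\in I_v}\big(\log|L(\mathbf x)|_v-qc_v(L)\big)&\le\frac1n\Big(\sum_{v\in S}\sum_{L\in I_v}\log|L(\mathbf x)|_v+2\eta q\Big)\\&=\frac1n\Big(\sum_v\log|\det I_v|_v+1-\frac g2\Big)\\&\le\frac1n\sum_v\log|\det I_v|_v-\delta q.\end{aligned}$$
Pass to a large Galois extension $E$. For each $w\mid v$ fix $\sigma$ as in (4), and put $I_w=\sigma I_v$ and $c_w(\sigma L)=n_wc_v(L)$. The last inequality becomes (6). Lemma 1 with $\mathcal M=\mathcal L$ and $R=2nd$ gives at most $4^nn^c\log^2(2d)$ subspaces for each $\xi$.

*Now suppose that $g(\mathbf x)<4n\log n$.* Then $\omega(\mathbf x)\le\eta^{-1}n\log n$ by (17). Put $\theta=1/(20n)$. For archimedean $v$ write $|a|_v=|\iota_va|^{\varepsilon_v}$ with $\iota_v$ a complex embedding, and note that $\varepsilon_v\ge1/(2s)$. We can divide these points into at most $n^{cns}$ classes such that on each class, for $v\in S$ and $L\in I_v$:

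- $\ell_v(L,\mathbf x)$ varies by at most $\theta/(2ns)$;
- if $v$ is archimedean, the argument of $\iota_vL(\mathbf x)$ varies by at most $\theta$.

Take $\mathbf y_1,\dots,\mathbf y_n$ in one class and put $\Delta_v=\det(L(\mathbf y_j))_{L\in I_v,\,j}$. At an archimedean place, scaling the rows and columns of this matrix makes its first column all ones and puts every entry within $4\theta$ of 1. Subtract the first column from the others. At the other places of $S$ use the ultrametric inequality. For all $v\in S$ we obtain
$$\log|\Delta_v|_v\le\frac1n\sum_j\sum_{L\in I_v}\log|L(\mathbf y_j)|_v+\frac\theta s+\varepsilon_v\log\big(n!(4\theta)^{n-1}\big).$$
Also $\sum_{v\notin S}\log|\Delta_v|_v\le B$, and $B\le g(\mathbf y_j)$ by (17). If the $\mathbf y_j$ were independent, we would get
$$0=\sum_v\log\frac{|\Delta_v|_v}{|\det I_v|_v}\le1-\frac1n\sum_jg(\mathbf y_j)+B+\theta-\log5<0.$$
So each class lies in a proper subspace. This completes Step 5.

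By (3), (18) and Step 5, the remaining points have a cover of total weight at most
$$n^{cns}\log^2(2d)\le n^{2cns}+\log^4(2d).$$
Since $\log^4(2d)\le cd$, adding the weights from Steps 1–3 proves the proposition. ∎

We will apply Proposition 1 to components, as follows. Let $\mathcal L'$ be a component of rank $n'\ge2$ of a system over $K$, and suppose it has $r$ conjugates, so that $rn'\le n$. The fixed field $K'$ of its stabilizer has degree $r$ over $K$. The span of $\mathcal L'$ has a basis defined over $K'$, which gives a $K$-linear map
$$\psi:K^n\to(K')^{n'}.\tag{19}$$
Through $\psi$, the component $\mathcal L'$ becomes a connected system over $K'$. The image of $\psi$ spans $(K')^{n'}$, so a cover of $\psi(\mathcal X)$ pulls back to a cover of $\mathcal X$.

For the rest of this section $K=\mathbb Q$ and $F\in\mathbb Z[\mathbf X]$ is of finite type and degree $d$. Let $F_j$ be its distinct primitive irreducible factors and $d_j$ their degrees. Let $\mathcal L_j$ be the Galois orbit of linear factors of $F_j$. Since $F$ has no non-trivial rational zero, each $\mathcal L_j$ has rank $n$. Write $\mathcal L_J=\bigcup_{j\in J}\mathcal L_j$.

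For $\mathbf x\in\mathbb Z^n\setminus\{\mathbf 0\}$, Gauss's lemma gives
$$a_j(\mathbf x):=\frac1{d_j}\log|F_j(\mathbf x)|=\sum_{p<\infty}\mathbb E_\sigma\log\frac{\|\sigma L\|_p}{|\sigma L(\mathbf x)|_p}\ge0\qquad(L\in\mathcal L_j).\tag{20}$$
Combining this with (8) and $|\det I|_p\le\prod_{L\in I}\|L\|_p$, we get
$$\mathbb E_\nu\phi(I,\mathbf x)\le n\max_{j\in J}a_j(\mathbf x)\tag{21}$$
for every invariant probability measure $\nu$ on the bases in $\mathcal L_J$.

**Proposition 2.** *Let $M\ge1$ and $R\ge1+\log M$. Suppose that $\mathcal X\subset\mathbb Z^n\setminus\{\mathbf 0\}$ has diameter at most $R$ for $\mathcal L_j$, and that $a_j\le\log M$ on $\mathcal X$. Then*
$$\pi(\mathcal X)\ll M^{n-1}R^{(n-1)^2},\qquad|\mathcal X|\ll M^nR^{n-1}+M^{n-1}R^{n^2}.$$

*Proof.* We use induction on $n$. In one variable $|\mathcal X|\le2M$. On the integer points of a rational hyperplane, $F_j$ is an integer multiple of a power of a primitive irreducible form, and the function (20) for that form is at most $a_j$. So the second estimate in $n-1$ variables gives the first in $n$ variables.

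For the second estimate, apply Lemma 4 with any invariant $\nu$ on the bases in $\mathcal L_j$, taking $A=3+n\log M$ and $\epsilon=1/R$. By (21) and $\operatorname{osc}\le2R$, every point of $\mathcal X$ satisfies (9). ∎

Each orbit $\mathcal L_j$, $j\in J$, has rank $n$ and so meets every component of $\mathcal L_J$. Thus $G$ permutes these components transitively.

**Proposition 3.** *Suppose $\mathcal L_J$ has $r$ components and $|J|\le2n/r$. Let $D\ge1$, and let $\mathcal X\subseteq\mathbb Z^n\setminus\{\mathbf 0\}$ be a set on which $a_j\le D$ for all $j\in J$. After removing a subset with $\operatorname{cov}\ll d$, the following holds: for any remaining $\mathbf x,\mathbf y$, the function $\log|L(\mathbf x)/L(\mathbf y)|$ varies by $\ll D$ on each component of $\mathcal L_J$.*

*Proof.* If $r=n$, each component is a single form. Otherwise apply Proposition 1, through (19), to one component $\mathcal L'$. It has rank $n/r$ and $|J|$ orbits over $K'$. Let $S$ be the set of archimedean places of $K'$, and let $b_v(L)=\log\|L\|_v$ in the standard coordinates. The sum in (20) is unchanged when computed over $K'$, so (10) holds.

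Any two extensions of a place of $K'$ differ by an automorphism preserving $\mathcal L'$, and $\varepsilon_v\ge1/n$ for $v\in S$. So (11) gives a bound $\ll D$ on $\mathcal L'$ under every complex embedding. Equivalently, it holds on every component under a fixed embedding. ∎

**Proposition 4.** *Let $M,t\ge1$ and fix $j$. The set of non-zero $\mathbf x\in\mathbb Z^n$ with*
$$a_j(\mathbf x)\le\log M,\qquad a_i(\mathbf x)\le t+\log M\quad\text{for all }i$$
*is the union of a set with $\operatorname{cov}\ll d$ and a set of cardinality $\ll t^{n-1}M^n$.*

*Proof.* Complex conjugation is transitive on the components of the system of all linear factors of $F$. For otherwise we could write $\mathbb R^n=W_1\oplus W_2$ and $F=F'F''$, where $F'$ and $F''$ are forms on $W_1$ and $W_2$. Their degrees would be proportional to the dimensions, by the transitivity of $G$. Scaling $W_1$ by $z^{\dim W_2}$ and $W_2$ by $z^{-\dim W_1}$ would preserve both $F$ and volume for every $z>0$, forcing $V(F)=\infty$.

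So there are $r\le2$ components. In one of them choose a connected subset of full rank with fewer than $2n/r$ elements. Let $J$ consist of $j$ and the indices of the orbits meeting this subset. Then $|J|\le2n/r$, and $\mathcal L_J$ also has $r$ components, permuted transitively by complex conjugation.

Put $R=1+\log M$. Apply Proposition 3 to $J$ with $D=t+R$, and to $\{j\}$ with $D=R$. Let $\mathcal X$ be the set which remains.

For $\mathbf x,\mathbf y\in\mathcal X$ the function $f(L)=\log|L(\mathbf x)/L(\mathbf y)|$ is invariant under complex conjugation. Its mean on $\mathcal L_j$ is $a_j(\mathbf x)-a_j(\mathbf y)$, of absolute value at most $R$. Hence $\mathcal X$ has diameter $\ll t+R$ for $\mathcal L_J$.

*Suppose $t\ge R$.* Fix $\mathbf y\in\mathcal X$. The system $\mathcal L_j$ has at most $n$ components, all of the same size, and $f$ varies by $\ll R$ on each. The means of $f$ on these components are $O(t)$, and their sum is $O(R)$. So $\mathcal X$ splits into $\ll(t/R)^{n-1}$ sets of diameter $\ll R$ for $\mathcal L_j$. Since $R^{n^2}\ll M$, Proposition 2 shows that each has $\ll M^nR^{n-1}$ points. This gives the required bound.

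*Suppose $t<R$.* Then $\mathcal X$ has diameter $\ll R$ for $\mathcal L_J$. We apply Lemma 4 twice with $A=2+n\log M$. By Proposition 2, the second term in its bound is $\ll M^{n-1}R^{n^2}\ll M^n$.

Take $\nu$ from Lemma 3 for $\mathcal L_J$, and let $\mathbf x_0$ minimize $\tau_\infty$ on $\mathcal X$. At the infinite place the function $\bar f$ of Lemma 3 is constant, by complex conjugation. So Lemma 3 and (7) give
$$\mathbb E_{\nu'}\operatorname{osc}(I,\mathbf x)\le8n^2\tau_\infty(\mathbf x)\tag{22}$$
for every invariant probability measure $\nu'$ on the bases in $\mathcal L_J$.

For the points with $\tau_\infty(\mathbf x)\le4nt$, use an invariant $\nu'$ on the bases in $\mathcal L_j$, with $\epsilon=1/(32n^3t)$. By (21) and (22) they satisfy (9). So there are $\ll t^{n-1}M^n$ of them.

For the points with $\tau_\infty(\mathbf x)>4nt$, use $\nu$ itself, with $\epsilon=1/(32n^2)$. By (21) we have $A-\bar\phi_\infty\ge2-nt$, and $2-nt\le0$. Hence
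$$(A-\phi-\epsilon\operatorname{osc})^+\ge Y_\infty^++2-nt-\epsilon\operatorname{osc}.$$
The right side has mean at least $\tau_\infty/2+2-nt-\tau_\infty/4>1$. So these points also satisfy (9), and there are $\ll M^n$ of them. ∎

## 3. Proof of Theorems 1 and 2

*Proof of Theorem 2.* Let $\mathbf x$ be a solution to (2) and let $v\notin S$. By Gauss's lemma, $|F(\mathbf x)|_v=1$ forces
$$|L(\mathbf x)|_v=\|L\|_v\tag{23}$$
for every linear factor $L$ of $F$ and every extension of $v$.

Put $\Omega=4^nn^csd+n^{cns}$ with $c$ large. We show by induction on $k$ that the solutions in any $k$-dimensional subspace $W$ have a weighted cover by toric subspaces, of total weight at most $\Omega^{k-1}$. Here $W$ itself may be used, so the claim is clear if $W$ is toric or contains no solution. This includes the case $k=1$.

Otherwise normalize the distinct linear factors of $F|_W$ to equal 1 at some solution. They form a system on $W$ whose orbits have size at most $d$. Since $W$ is not toric, this system has a component of rank $n'\ge2$. Pass to that component through (19), and then to a connected subsystem with fewer than $2n'$ orbits.

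Apply Proposition 1 with the at most $rs$ places of $K'$ above $S$. By (23), condition (10) holds with $b_v=0$ and $D=0$. Since $rn'\le n$, the solutions in $W$ have a cover by proper subspaces of $W$ of total weight at most $\Omega$. Applying the induction hypothesis to each of these subspaces proves the claim.

It remains to remove the weights. Fix a solution $\mathbf x$ and independent linear factors $L_1,\dots,L_n$, normalized by $L_i(\mathbf x)=1$. On a toric subspace $W\ni\mathbf x$, the restrictions of the $L_i$ span the dual space, so they fall into exactly $\dim W$ classes of equal forms. Thus $W$ is cut out by the equalities within these classes. It follows that at most $n^n$ toric subspaces pass through $\mathbf x$.

So every solution lies in a toric subspace of weight at least $n^{-n}$. The number of such subspaces is at most
$$n^n\Omega^{n-1}\le(c^nsd)^{n-1}+n^{cn^2s}.\qquad∎$$

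*Proof of Theorem 1.* If the linear factors have rank less than $n$, their common kernel contains a non-zero integer point, and there are either no solutions or infinitely many. So we may apply Theorem 2 with $K=\mathbb Q$ and $s=1$. It suffices to show that a finite family has at most $6^n$ members.

Let $W$ be toric and contain a solution $\mathbf x$. Let $\mathcal L$ be the system of factors of $F|_W$, normalized by $L(\mathbf x)=1$. The Galois-equivariant functions $\mathcal L\to\overline{\mathbb Q}$ form an étale algebra $\mathcal A$ of dimension $|\mathcal L|=\dim W$. The map $\mathbf y\mapsto(L(\mathbf y))_L$ identifies $W$ with $\mathcal A$, and $W\cap\mathbb Z^n$ with a lattice $\Lambda\ni1$. By (23), the solutions in $W$ are the units of the maximal order of $\mathcal A$ which lie in $\Lambda$.

These include the units of the order $\{\alpha:\alpha\Lambda\subseteq\Lambda\}$, which have finite index in the full unit group. If the family is finite, the full unit group is therefore finite. Then $\mathcal A$ is a product of copies of $\mathbb Q$ and imaginary quadratic fields, and it has at most $6^n$ units. ∎

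## 4. Proof of Theorems 3 and 4

Put $M=m^{1/d}$. If $F_j$ has multiplicity $k_j$ in $F$, put $\alpha_j=k_jd_j/d$. Then $\alpha_j\ge1/d$ and $\sum_j\alpha_j=1$, and every non-zero solution to (1) satisfies
$$\sum_j\alpha_ja_j(\mathbf x)\le\log M.\tag{24}$$

Both proofs are by induction on $n$, starting from the bound $2M+1$ in one variable. The restriction of $F$ to the integer points of a rational hyperplane again has degree $d$ and is of finite type. It is a norm form if $F$ is. Let $\Pi$ be the largest number of solutions to (1) in such a hyperplane.

*Proof of Theorem 3.* For a non-zero solution $\mathbf x$ put
$$u_j=1+\log M-a_j(\mathbf x),\qquad u=\sum_j\alpha_ju_j^+.$$
By (24), $\sum_j\alpha_ju_j\ge1$. So $u\ge1$ and $\sum_j\alpha_j(-u_j)^+\le u$. It follows that
$$a_i(\mathbf x)\le1+\log M+du\quad\text{for all }i,\qquad\sum_{j:\,u_j\ge u/2}\alpha_ju_j\ge\frac u2\ge\frac12.$$

Suppose $u_j\ge u/2$, and put $k=\lceil u_j\rceil$ and $M_k=Me^{2-k}$. Then
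$$0\le a_j(\mathbf x)\le\log M_k,\qquad a_i(\mathbf x)\le3dk+\log M_k\quad\text{for all }i.\tag{25}$$
Let $\mathcal X_{j,k}$ be the set of non-zero solutions satisfying (25). We have shown that at every non-zero solution
$$\sum_j\ \sum_{1\le k\le2+\log M}2\alpha_jk\,1_{\mathcal X_{j,k}}\ge1.$$
By Proposition 4 and (3), $|\mathcal X_{j,k}|\ll(dk)^{n-1}M_k^n+d\,\Pi$. Therefore
$$N_F(m)\ll d^{n-1}M^n\sum_{k\ge1}k^ne^{-nk}+d(1+\log M)^2\,\Pi.$$
The induction hypothesis gives $\Pi\ll d^{n-2}M^{n-1}$, and $(1+\log M)^2\ll M$. So $N_F(m)\ll d^{n-1}M^n$. ∎

*Proof of Theorem 4.* There is only one index $j$. So (24), Proposition 4 with $t=1$, and (3) give $N_F(m)\ll M^n+d\,\Pi$. By induction,
$$N_F(m)\ll\sum_{k=1}^nd^{n-k}M^k\ll M^n+d^{n-1}M.\qquad∎$$

## 5. Some Examples

The examples below prove Theorem 5. Again $M=m^{1/d}$. For an algebraic integer $\theta$ of degree $d\ge2n$ put
$$F_\theta(\mathbf X)=N_{\mathbb Q(\theta)/\mathbb Q}(X_1+\theta X_2+\dots+\theta^{n-1}X_n).$$

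This norm form is non-degenerate, and hence of finite type. For suppose that the span of $1,\theta,\dots,\theta^{n-1}$ contained a non-zero multiple of a subfield of degree $r\ge2$. On the corresponding $r$-dimensional subspace, the linear factors would fall into $r$ classes of $d/r$ proportional forms. Some non-zero complex vector would be annihilated by $r-1$ of these classes. This would give a non-zero polynomial of degree less than $n$ with at least $d/2\ge n$ roots.

**Example 1.** Let $\theta$ be a root of $(T-1)(T-2)\cdots(T-d)-1$, which is irreducible by a classical observation of Schur. The numbers $\theta-i$ are units. For $n=2$ this is the standard example showing that the bound of [BS] is sharp.

In general, each product of at most $n-1$ of the polynomials $T-i$, with repetitions allowed, gives a solution to $|F_\theta(\mathbf x)|=1$. There are $\binom{d+n-1}{n-1}$ such products, and no two are proportional. So Theorem 1 is sharp, as is the exponent of $d$ in Theorem 2. Taking integer multiples of these solutions gives
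$$N_{F_\theta}(m)\ge2\binom{d+n-1}{n-1}\lfloor M\rfloor\gg d^{n-1}M.$$

**Example 2.** Let $\theta=2^{1/d}$. Then $|F_\theta(\mathbf x)|\le(2n\max_i|x_i|)^d$, so $N_{F_\theta}(m)\gg M^n$. Together with Example 1, this shows that Theorem 4 is sharp for every $m$.

**Example 3.** Write $d=kn+d_0$ with $k\ge1$ and $2n\le d_0<3n$. Let $F_0$ be the form of degree $d_0$ from Example 2. Let $F_1$ be the norm form on an integral basis of a fixed totally real field of degree $n$, and put $F=F_1^kF_0$. Since $|F|\ge|F_0|$ on $\mathbb Z^n$, the form $F$ is of finite type by [T1, Theorem 2].

Let $\kappa>0$ be small in terms of $n$, and let $M$ be large in terms of $n$ and $\kappa$. The field contains $\gg M^n$ pairwise non-associate non-zero integers whose conjugates have absolute value at most $\kappa M$. By Dirichlet's unit theorem it contains $\gg k^{n-1}\gg d^{n-1}$ units whose conjugates have absolute value at most $2^{k/3}$.

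The products of these integers with these units are distinct, and their coordinate vectors satisfy
$$|F_1(\mathbf x)|\le(M/2)^n,\qquad|F_0(\mathbf x)|\le(2^{k/3}M)^{d_0}\le2^{kn}M^{d_0}.$$
So $|F(\mathbf x)|\le M^d=m$, and $N_F(m)\gg d^{n-1}M^n$. When $M$ is bounded in terms of $n$, Example 1 gives the same lower bound. Thus Theorem 3 is sharp for every $m$, and Theorem 5 is proved. ∎

## References

[BS] E. Bombieri and W. M. Schmidt, *On Thue's equation*, Invent. Math. **88** (1987), 69–81.

[E1] J.-H. Evertse, *The number of solutions of decomposable form equations*, Invent. Math. **122** (1995), 559–601.

[E2] J.-H. Evertse, *On the norm form inequality $|F(\mathbf x)|\le h$*, Publ. Math. Debrecen **56** (2000), 337–374.

[EF] J.-H. Evertse and R. G. Ferretti, *A further improvement of the Quantitative Subspace Theorem*, Ann. of Math. **177** (2013), 513–590.

[EG] J.-H. Evertse and K. Győry, *The number of families of solutions of decomposable form equations*, Acta Arith. **80** (1997), 367–394.

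[O] J. Oxley, *Matroid Theory*, 2nd ed., Oxford University Press, 2011.

[S1] W. M. Schmidt, *Norm form equations*, Ann. of Math. **96** (1972), 526–551.

[S2] W. M. Schmidt, *The number of solutions of norm form equations*, Trans. Amer. Math. Soc. **317** (1990), 197–227.

[S3] W. M. Schmidt, *Diophantine Approximations and Diophantine Equations*, Lecture Notes in Math. 1467, Springer, 1991.

[St] C. L. Stewart, *On the number of solutions of decomposable form inequalities*, arXiv:2410.01097.

[T1] J. L. Thunder, *Decomposable form inequalities*, Ann. of Math. **153** (2001), 767–804.

[T2] J. L. Thunder, *Asymptotic estimates for the number of integer solutions to decomposable form inequalities*, Compositio Math. **141** (2005), 271–292.
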